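\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\scc}{scc}

\title{Flows and short cycle covers in bridgeless graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
A \emph{cycle cover} of a graph is a collection of cycles that together
contain every edge. Its length is the sum of the lengths of these cycles.
Tutte's 5-flow Conjecture would give every bridgeless graph with $m$ edges a
cycle cover of length at most $\frac85m$. Unconditionally, the constant has
stood at $\frac53$ since 1983. The main result of this article is that every
bridgeless graph has a cycle cover of length at most
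$\frac{156}{95}m<1.6422\,m$. The cover is made of three even subgraphs, and the
bound holds for arbitrary non-negative edge weights. We double a 2-factor of a
cubic graph, apply a recent circular flow theorem of Jafari and Naserasr, and
round the resulting flow at random to a $\Z_4$-flow with few zeros. We do not
reach $\frac85m$, and the 5-flow Conjecture remains open.
\end{abstract}

\section{Bisections and cycle covers as tests of the 5-flow Conjecture}

This section recalls the earlier work and the two tools that we need. Graphs
are finite and may have loops and parallel edges.

\begin{definition}
For a real $r\ge2$, a \textbf{circular nowhere-zero $r$-flow} in a graph $G$
consists of an orientation of $G$ and edge values in $[1,r-1]$ such that inflow
equals outflow at every vertex. The infimum of the numbers $r$ for which such a
flow exists is denoted by $\phi_c(G)$.
\end{definition}

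The following notation is used throughout, for a graph $G=(V,E)$.
\begin{itemize}
\item $E(X)$ is the \textbf{edge-cut} between $X\subseteq V$ and
$V\setminus X$. A \textbf{$k$-cut} is an edge-cut with exactly $k$ edges.
\item An \textbf{even subgraph} is a set of edges in which every vertex has
even degree. It is an edge-disjoint union of cycles. The symmetric difference
$A\triangle B$ of two even subgraphs is again even.
\item Once $G$ is oriented, the \textbf{excess} of $x:E\to\mathbb R$ at a
vertex is the outflow minus the inflow. An integer function whose excesses are
all divisible by $k$, read modulo $k$, is a \textbf{$\Z_k$-flow}.
\item $\|a\|_k$ is the distance from the real number $a$ to the nearest
multiple of $k$, and $(a)_+=\max(a,0)$.
\end{itemize}

Tutte \cite{tutte} conjectured that $\phi_c(G)\le5$ for every bridgeless graph
$G$. By a theorem of Jaeger \cite{jaeger}, a cubic graph has this property if
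and only if its vertices split into two equal parts $V_1,V_2$ such that, for
all $X\subseteq V$,
\begin{equation}\label{eq:jaeger}
\bigl|\,|V_1\cap X|-|V_2\cap X|\,\bigr|\le\tfrac35|E(X)|.
\end{equation}
Esperet, Mazzuoccolo and Tarsi \cite{emt} found, in every cubic graph, a
bisection that satisfies \eqref{eq:jaeger} whenever $X$ lies inside one part.
They thereby proved a local consequence of the conjecture. Our subject is a
global consequence.

\begin{definition}
A \textbf{cycle cover} of $G$ is a collection of cycles whose union is $E$. Its
\textbf{length} is the sum of the lengths of its cycles. The least length of a
cycle cover of a bridgeless graph $G$ is denoted by $\scc(G)$.
\end{definition}

Bermond, Jackson and Jaeger \cite{bjj} and Alon and Tarsi \cite{at} proved that
$\scc(G)\le\frac53|E|$. The Shortest Cycle Cover Conjecture of \cite{at} asks
for $\frac75|E|$. Two intermediate bounds follow from Tutte's conjectures. The
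5-flow Conjecture implies $\frac85|E|$, by Jamshy, Raspaud and Tarsi
\cite{jrt}, and the 3-flow Conjecture implies $\frac{44}{27}|E|$, by Fan
\cite{fan93}.

Unconditional improvements are known for cubic graphs \cite{luk}, for graphs of
minimum degree three \cite{kklns,fan17}, and for graphs with a limited
proportion of vertices of degree two \cite{kl}. The general problem is a
weighted one, because edges can be subdivided at will. To our knowledge, no
constant smaller than $\frac53$ has been proved for it.
Theorem~\ref{th:main} provides one.

Our first tool was proved by Jafari \cite{jafari} for 5-edge-connected graphs.
The form below is due to Naserasr \cite[Theorem~1]{naserasr}, taking $q=5$ and
all edges negative.

\begin{theorem}\label{th:ten}
If a graph $H$ has no $1$-cut and no $3$-cut, then $\phi_c(H)<\frac{10}3$.
\end{theorem}

The second tool is the standard integrality of flows.

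\begin{lemma}\label{lem:round}
Let $x$ be a real function on the edges of an oriented graph, with an integer
excess at every vertex. There is a random integer function $y$ with the same
excesses as $x$ such that, for every edge $e$,
\[
y(e)\in\{\lfloor x(e)\rfloor,\lceil x(e)\rceil\}
\quad\text{and}\quad \mathbb E\,y(e)=x(e).
\]
Moreover, $\Pr[\,y(e)\equiv0 \pmod 4\,]=(1-\|x(e)\|_4)_+$.
\end{lemma}

\begin{proof}
The functions that lie between $\lfloor x\rfloor$ and $\lceil x\rceil$ and have
the excesses of $x$ form a polytope. Its vertices are integral, since the
incidence matrix of an oriented graph is totally unimodular. Write $x$ as a
convex combination of vertices and use the coefficients as probabilities. Then
$y(e)$ equals a given integer $n$ with probability $(1-|x(e)-n|)_+$, which
gives the last statement.
\end{proof}

We call such a function $y$ a \textbf{rounding} of $x$.

\section{On 4-flows that vanish inside a 2-factor}

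We begin by reducing the problem to counting the zeros of a $\Z_4$-flow. The
reduction is classical and belongs to the line of work in
\cite{bjj,at,fan93,kklns}. We prove the version that we use.

\begin{lemma}\label{lem:three}
Let $F$ be an even subgraph of a graph $G$, and suppose that the set $Z$ of
zeros of some $\Z_4$-flow is contained in $F$. Then $G$ has three even
subgraphs that cover each edge of $F\setminus Z$ once, each edge outside $F$
twice, and each edge of $Z$ three times.
\end{lemma}

\begin{proof}
Represent the flow by an integer function $y$. The edges on which $y$ is odd
form an even subgraph $D_1$. Let $h$ have zero excess everywhere, be $\pm1$ on
$D_1$ and be $0$ elsewhere. The function $(y-h)/2$ is integral and has even
excesses, so the edges on which it is odd form an even subgraph $D_2$.

An edge outside $D_1$ belongs to $D_2$ exactly when $y(e)\equiv2\pmod4$. Hence
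$D_1\cup D_2=E\setminus Z$. With $D_3=D_1\triangle D_2$, each edge outside $Z$
lies in exactly two of $D_1,D_2,D_3$, and each edge of $Z$ lies in none. The
three subgraphs $F\triangle D_i$ are as required.
\end{proof}

\begin{definition}
A perfect matching $M$ of a cubic graph is \textbf{good} if it contains no
$3$-cut. A random $\Z_4$-flow is \textbf{$c$-safe} for $M$ if it never vanishes
on an edge of $M$, and vanishes on each other edge with probability at most
$c$.
\end{definition}

\begin{lemma}\label{lem:good}
Every bridgeless cubic graph has a random good perfect matching that contains
each edge with probability $\frac13$.
\end{lemma}

\begin{proof}
In a cubic graph, $|E(X)|$ and $|X|$ have the same parity. So $|E(X)|\ge3$
whenever $|X|$ is odd. By Edmonds' description of the perfect matching polytope
\cite{edmonds}, the constant vector $\frac13$ is then a convex combination of
perfect matchings.

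If $E(X)$ is a 3-cut, then $|X|$ is odd, so every perfect matching meets
$E(X)$. The matchings in the combination meet it in one edge on average, and
therefore each of them meets it in exactly one edge.
\end{proof}

\begin{proposition}\label{prop:red}
Suppose that every good perfect matching of every bridgeless cubic graph has a
$c$-safe flow. Then, for every bridgeless graph $G=(V,E)$ and every weight
function $w:E\to[0,\infty)$, there are three even subgraphs that cover $E$ and
have total weight at most $\frac43(1+c)\,w(E)$.
\end{proposition}

\begin{proof}
Discard isolated vertices. Replace each vertex, of degree $d\ge2$, by a cycle
of $d$ new edges of weight zero, and attach the $d$ old edge-ends to distinct
vertices of that cycle. The new graph is cubic and bridgeless. The old edges in
any of its even subgraphs form an even subgraph of $G$. We may therefore assume
that $G$ is cubic.

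Choose $M$ as in Lemma~\ref{lem:good}, then choose a $c$-safe flow for $M$, and
apply Lemma~\ref{lem:three} to the 2-factor $F=E\setminus M$. The expected
number of times that a given edge is covered is at most
\[
\tfrac13\cdot2+\tfrac23(1+2c)=\tfrac43(1+c).
\]
Some outcome has total weight at most the expectation.
\end{proof}

The bound $\frac53$ corresponds to $c=\frac14$. This is the value obtained by
taking any $\Z_4$-flow that is nowhere zero on $M$ and adding a uniformly
random constant around each cycle of $F$. Fan's conditional bound
$\frac{44}{27}$ corresponds to $c=\frac29$, and rests on a nowhere-zero 3-flow
in the contracted graph $G/F$. From \cite{fan93} we take the idea that a flow
better than a 4-flow on $G/F$ should give a shorter cover. Since 3-flows are
not known to exist there, we use a circular flow instead, and we take it in a
graph that also keeps track of the edges of $F$.

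\begin{lemma}\label{lem:double}
Let $M$ be a good perfect matching of a bridgeless cubic graph $G$, and let
$G^+$ arise from $G$ by doubling every edge of $F=E\setminus M$. Then $G^+$ has
an integer flow all of whose values have absolute value in $\{3,4,5,6,7\}$.
\end{lemma}

\begin{proof}
Every edge-cut of $G$ meets $F$ in an even number of edges. A cut that meets
$F$ thus has at least four edges in $G^+$. A cut that avoids $F$ lies in $M$,
and is neither a 1-cut nor a 3-cut. By Theorem~\ref{th:ten}, $G^+$ has a
circular nowhere-zero $\frac{10}3$-flow. Multiply it by $3$ and take a
rounding.
\end{proof}

The lemma has a simple reading in terms of bisections. Orient the 5-regular
graph $G^+$ so that all flow values are positive. Every out-degree is then 2 or
3, because $4\cdot3>7$. The two classes of vertices form a bisection
$(V_1,V_2)$ of $G$. At most $\frac7{10}$ of the edges of a cut of $G^+$ point
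the same way, so
\[
\bigl|\,|V_1\cap X|-|V_2\cap X|\,\bigr|
\le\tfrac25|E(X)\cap M|+\tfrac45|E(X)\cap F|.
\]
This gives \eqref{eq:jaeger} for every cut with at least half of its edges in
$M$. It complements the bisection constructed at the end of \cite{emt}, which
separates the ends of each edge of $M$ and hence satisfies \eqref{eq:jaeger}
for every cut with at most $\frac35$ of its edges in $M$.

\section{Cycle covers shorter than $\frac53|E|$}

\begin{theorem}\label{th:main}
Let $G=(V,E)$ be a bridgeless graph with non-negative edge weights $w$. Then
$E$ can be covered by three even subgraphs of total weight at most
$\frac{156}{95}\,w(E)$. In particular, $\scc(G)\le\frac{156}{95}|E|$.
\end{theorem}

Since $\frac43\bigl(1+\frac{22}{95}\bigr)=\frac{156}{95}$, it is enough by
Proposition~\ref{prop:red} to construct $\frac{22}{95}$-safe flows. Three
claims prepare the construction.

Fix a bridgeless cubic graph $G$ and a good perfect matching $M$, and let
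$F=E\setminus M$. Orient $M$ arbitrarily and each cycle of $F$ cyclically. The
indicator function $\one_F$ then has zero excess at every vertex.

\begin{claim}\label{cl:phi}
There is a function $\varphi:E\to\{1,\dots,9\}$, with all excesses divisible by
$10$, such that $3\le\varphi(e)\le7$ for every $e\in M$.
\end{claim}

\begin{proof}
Give both copies of an edge of $F$ the orientation of that edge, and reduce the
flow of Lemma~\ref{lem:double} modulo 10. All its values are then in
$\{3,\dots,7\}$. On an edge of $F$, add the values of the two copies and a
further 5. This gives a $\Z_{10}$-flow in $G$. Its value on each edge of $F$ is
congruent to one of $11,\dots,19$, and so is nonzero.
\end{proof}

Fix such a function $\varphi$. We turn it into a $\Z_4$-flow in two different
ways. The first is a shift along $F$ by a half-integer, followed by scaling.

\begin{claim}\label{cl:A}
For every $t\in\frac12+\Z$ there is a random $\Z_4$-flow $A_t$ that never
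vanishes on $M$, and vanishes on an edge $e\in F$ with the following
probability:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
\|\varphi(e)-t\|_{10}&\frac12&\frac32&\ge\frac52\\ \hline
\text{probability}&\frac{12}{15}&\frac6{15}&0
\end{array}
\]
\end{claim}

\begin{proof}
The excesses of $x=\frac25(\varphi-t\one_F)$ are divisible by 4. Let $A_t$ be a
rounding of $x$, read modulo 4. On $M$ we have $\frac65\le x\le\frac{14}5$, so
the rounded value is 1, 2 or 3. By Lemma~\ref{lem:round}, an edge $e\in F$ gets
the value zero with probability
$\bigl(1-\frac25\|\varphi(e)-t\|_{10}\bigr)_+$.
\end{proof}

The second way passes to an integer flow, as in Tutte's conversion of modular
flows \cite{tutte}, and then reads that flow modulo 12 instead of modulo 10.

\begin{claim}\label{cl:B}
For every $j\in\Z$ there is a random $\Z_4$-flow $B_j$ that never vanishes on
$M$, and vanishes on an edge $e\in F$ with the following probability:
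\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
\|\varphi(e)-j\|_{10}&0&1&2&3&\ge4\\ \hline
\text{probability}&\frac{10}{15}&\frac9{15}&\frac3{15}&\frac1{15}&0
\end{array}
\]
\end{claim}

\begin{proof}
Define $u:E\to\{0,\dots,9\}$ by $u\equiv\varphi+(5-j)\one_F\pmod{10}$. The
excesses of $u$ are divisible by 10. We have $u=\varphi$ on $M$, and
$|u(e)-5|=\|\varphi(e)-j\|_{10}$ for $e\in F$.

Let $y$ be a rounding of $u/10$, and put $g=u-10y$. Then $g$ has zero excess
everywhere, and
\[
g(e)=\begin{cases}
u(e)&\text{with probability }1-u(e)/10,\\
u(e)-10&\text{with probability }u(e)/10.
\end{cases}
\]
In particular, $3\le|g(e)|\le7$ for $e\in M$, whatever the outcome.

Given $g$, let $B_j$ be a rounding of $x=\frac13(g-6\one_F)$, read modulo 4. On
$M$ we have $1\le|x|\le\frac73$, so the rounded value is $\pm1$, $\pm2$ or
$\pm3$.

Now let $e\in F$ and write $a=u(e)$. Conditionally on $g$, the edge $e$ gets
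the value zero with probability $\bigl(1-\frac13\|g(e)-6\|_{12}\bigr)_+$. Here
$\|g(e)-6\|_{12}$ equals $|a-6|$ if $g(e)=a$, and equals $|a-4|$ if
$g(e)=a-10$. The overall probability is therefore
\[
\Bigl(1-\frac a{10}\Bigr)\Bigl(1-\frac{|a-6|}3\Bigr)_+
+\frac a{10}\Bigl(1-\frac{|a-4|}3\Bigr)_+ .
\]
This expression is unchanged when $a$ is replaced by $10-a$. For
$a=5,4,3,2,1,0$ its values are $\frac23,\frac35,\frac15,\frac1{15},0,0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose at random one of the eight flows
\[
A_{\pm1/2},\qquad A_{\pm7/2},\qquad A_{\pm9/2},\qquad B_{\pm1},
\]
with probabilities proportional to the weights in the table below. The two
flows of a row each receive the weight of that row, so the weights add up to
$2(3+9+1+6)=38$. The chosen flow never vanishes on $M$.

By Claim~\ref{cl:phi}, the value $\varphi(e)$ of an edge $e\in F$ falls in one
of the five columns. Each entry is 15 times the sum, over the two flows of its
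row, of the probability that the flow vanishes on $e$. The entries are read off
from Claims~\ref{cl:A} and~\ref{cl:B}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|ccccc}
 & &\multicolumn{5}{c}{\varphi(e)}\\
\text{flows}&\text{weight}&1,9&2,8&3,7&4,6&5\\ \hline
A_{\pm1/2}&3&18&6&0&0&0\\
A_{\pm7/2}&9&0&6&12&12&12\\
A_{\pm9/2}&1&0&0&6&18&24\\
B_{\pm1}&6&13&10&3&1&0\\ \hline
\multicolumn{2}{c|}{\text{weighted sum}}&132&132&132&132&132
\end{array}
\]
Hence every edge of $F$ gets the value zero with probability
\[
\frac{132}{15\cdot38}=\frac{22}{95}.
\]
The flow is $\frac{22}{95}$-safe for $M$, and Proposition~\ref{prop:red}
completes the proof.
\end{proof}

If one only wants some constant below $\frac53$, there is a shorter argument
that needs neither the doubled graph nor Claim~\ref{cl:B}.

\begin{proof}[Proof of the weaker bound $\frac{124}{75}$]
The graph $G/F$ has no 1-cut and no 3-cut. By Theorem~\ref{th:ten} and
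Lemma~\ref{lem:round}, it has a $\Z_{10}$-flow with values in $\{3,\dots,7\}$.
Extend this flow arbitrarily around the cycles of $F$ to a $\Z_{10}$-flow
$\varphi$ of $G$. The proof of Claim~\ref{cl:A} applies to $\varphi$, since it
does not use the absence of zeros on $F$. Take $A_t$, with $t$ uniform in
$\{\frac12,\frac32,\dots,\frac{19}2\}$. Each edge of $F$ gets the value zero
with probability $\frac1{10}\cdot\frac{6+12+12+6}{15}=\frac6{25}$, and
$\frac43\bigl(1+\frac6{25}\bigr)=\frac{124}{75}$.
\end{proof}

Theorem~\ref{th:main} closes $\frac7{19}$ of the gap between $\frac53$ and the
bound $\frac85$ implied by the 5-flow Conjecture. By
Proposition~\ref{prop:red}, the rest would follow if every good perfect
matching had a $\frac15$-safe flow. We do not know whether this is true.

\end{document}
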